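\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title{Leighton's Theorem for Complexes of Long Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Leighton's graph covering theorem to dimension two.
Two finite polygonal complexes with isomorphic universal covers have a common finite cover, provided that the links have girth at least four and that, for some $q\geq 2$, each edge lies in at most $q$ polygons and each polygon has more than $2q$ sides.
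No symmetry of the universal cover is assumed.
It follows that the uniform lattices of every Fuchsian building satisfying this inequality are quasi-isometrically rigid.
The main tool is a commensurability criterion for lattices acting on hyperbolic graphs, based on a coarse form of Tits' independence property.
\end{abstract}

\maketitle

By a theorem of Leighton~\cite{Leighton}, two finite graphs with the same universal cover also have a finite cover in common.
Bass and Kulkarni recast this in terms of tree lattices~\cite{BK}.
Woodhouse used the Haar measure to solve the underlying gluing equations, and so extended the theorem to graphs with fins~\cite{Woodhouse}.
For general $2$-complexes the statement is false, already for complexes covered by a product of trees~\cite{WiseCSC,BM}.
Haglund asked whether it holds for special cube complexes~\cite[Problem 2.4]{Haglund}.
Farb, Hruska and Thomas asked for conditions on the links of a polygonal complex that force all its uniform lattices to be commensurable~\cite{FHT}.

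The positive results in the literature are mainly of two kinds.
In the first, the universal cover is a quasi-tree, or a tree of spaces preserved by its automorphisms~\cite{Shepherd22,BS,SW,MSSW}.
In the second, it is a right-angled building or a Davis complex, and an unknown lattice is compared with a graph product or a Coxeter group~\cite{Haglund,Huang,Woodhouse23,Shepherd24}.
Here we impose only a local numerical condition.

A \emph{polygonal complex} is a combinatorial cell complex of dimension at most two, and its $2$-cells are called \emph{polygons}.
Write $|f|$ for the number of sides of a polygon $f$, and $q(e)$ for the number of sides of polygons that are attached to an edge $e$.
The complex is \emph{long} if
\begin{enumerate}
\item each vertex link is a simplicial graph without triangles, and
\item each polygon $f$ satisfies $|f|\geq 5$, and $|f|>q(e)+q(e')$ whenever $e,e'$ are consecutive sides of $f$.
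\end{enumerate}
The second condition holds if, for some $q\geq2$, we have $q(e)\leq q$ for all $e$ and $|f|>2q$ for all $f$.
Thus any finite collection of triangle-free links is allowed once the polygons have enough sides.

\begin{thm}\label{thm:covers}
Let $X_1$ and $X_2$ be finite, connected, long polygonal complexes with $\widetilde X_1\cong\widetilde X_2$.
Then $X_1$ and $X_2$ have a common finite cover.
\end{thm}

Leighton's theorem is the case without polygons.
We prove a stronger form that allows colours and torsion.
A \emph{uniform lattice} is a group of automorphisms with finite vertex stabilizers and finitely many orbits.
Automorphism groups carry the topology of pointwise convergence.

\begin{thm}\label{thm:lattices}
Let $P$ be a simply connected, locally finite, long polygonal complex with a colouring of its cells, and let $G$ be its group of colour preserving automorphisms.
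For any uniform lattices $\Gamma_1,\Gamma_2\leqslant G$, the set of $g\in G$ such that $g\Gamma_1g^{-1}$ is commensurable with $\Gamma_2$ is dense in $G$.
\end{thm}

The results of Haglund and Shepherd on buildings and Davis complexes put no bound on $q(e)$, so they are not contained in these theorems.
We do not claim that our inequality is optimal.

The Haar measure still solves the gluing equations in dimension two, but the resulting complex may be branched.
To avoid branching we split $\Gamma_1$ as a graph of free groups, and glue along entire edge spaces.
This splitting need not be preserved by $G$, and common covers of adjacent vertex spaces have no reason to agree along an edge space.
Our main idea is to choose the common covers of the edge spaces \emph{first}, and then to reweight the Haar measure on each vertex space by an infinite product of densities, one for each incident edge space.
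As in a classical Riesz product, the factors can be integrated out one at a time.
The property of $G$ that makes this possible is the following.

Let $X$ be a connected, locally finite, hyperbolic simplicial graph with coloured vertices, and let $G$ be its group of colour preserving automorphisms.
Subsets of $X$ are always sets of vertices, and $G_{(S)}$ is the pointwise stabilizer of $S$.
Two subsets are \emph{separated} if they have no common limit point in $\partial X$.
We say that $G$ is \emph{independent} if $G_{(S)}G_{(T)}$ is a neighbourhood of the identity whenever $S$ and $T$ are separated.
Equivalently, for every $g$ close enough to $1$, some $h\in G$ is trivial on $S$ and agrees with $g$ on $T$.
This is a coarse version of Tits' property (P) for trees~\cite{Tits}, and of its variants in~\cite{BEW}.

A hyperbolic group is a \emph{malnormal graph of free groups} if it acts on a tree, without inversions and with finite quotient, so that the vertex and edge stabilizers are free and quasiconvex, and so that distinct edges with a common vertex have trivially intersecting stabilizers.

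\begin{thm}\label{thm:criterion}
Let $X$ and $G$ be as above, with $G$ independent, and let $\Gamma_1,\Gamma_2\leqslant G$ be uniform lattices.
Suppose that a finite index subgroup of $\Gamma_1$ is a malnormal graph of free groups.
Then the set of $g\in G$ such that $g\Gamma_1g^{-1}$ is commensurable with $\Gamma_2$ is dense in $G$.
\end{thm}

The hypothesis on $\Gamma_1$ holds for every locally quasiconvex, virtually free-by-cyclic hyperbolic group (Lemma~\ref{lem:fbc}).
To prove independence for long complexes we adapt the perimeter method of McCammond and Wise~\cite{MW}, with compact open subgroups in place of subcomplexes.

\subsection{Applications to commensurators}

Liu proved that the commensurator of a uniform tree lattice is dense~\cite{Liu}.
Taking $\Gamma_1=\Gamma_2$ in Theorem~\ref{thm:lattices} gives the same conclusion in dimension two.

\begin{cor}
Let $P$ be a simply connected, locally finite, long polygonal complex.
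Every uniform lattice in $\Aut(P)$ has dense commensurator.
\end{cor}

\subsection{Applications to Fuchsian buildings}

The chamber of a Fuchsian building is a compact hyperbolic $k$-gon with sides numbered cyclically, and each edge of type $i$ lies in a fixed number $q_i\geq3$ of chambers.
Quasi-isometries of these buildings were analysed by Bourdon--Pajot~\cite{BP} and Xie~\cite{Xie}.
Their work reduces the quasi-isometric rigidity of a uniform lattice to a commensurability problem.
That problem was solved in~\cite{Haglund,Shepherd24} for buildings arising from graph products or Coxeter groups.
The next theorem makes no assumption on the angles, on the links, or on the way the links are assembled.

\begin{thm}\label{thm:buildings}
Let $\Delta$ be a locally finite Fuchsian building with $k>q_i+q_{i+1}$ for all $i$, and let $\Gamma$ be a uniform lattice in $\Aut(\Delta)$.
Every finitely generated group quasi-isometric to $\Gamma$ is abstractly commensurable with $\Gamma$.
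\end{thm}

\begin{proof}
The links of $\Delta$ are generalized polygons, hence simplicial and bipartite, so $\Delta$ is long.
By~\cite[Corollary 1.4]{Xie}, a finitely generated group $\Gamma'$ quasi-isometric to $\Delta$ acts properly and cocompactly on $\Delta$ by automorphisms.
Since $\Delta$ subdivides into a hyperbolic CAT(0) square complex, Agol's theorem~\cite{Agol} gives a torsion-free subgroup of finite index in $\Gamma'$.
This subgroup acts faithfully, so it is a uniform lattice in $\Aut(\Delta)$, and Theorem~\ref{thm:lattices} applies.
\end{proof}

\section{Tree decompositions and finite orbits}\label{sec:gluing}

In this section and the next we keep the hypotheses of Theorem~\ref{thm:criterion}.
Let $\Gamma\leqslant\Gamma_1$ be a finite index subgroup that is a malnormal graph of free groups, with tree $\cT$.
It is torsion-free, so it acts freely on $X$.
By Wise's quasiconvex hierarchy theorem~\cite{WiseBook} it is virtually compact special, so its quasiconvex subgroups are separable~\cite{HW}.
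Fix $r$ such that no nontrivial element of $\Gamma_2$ fixes a ball of radius $r$ pointwise.

\subsection{Restrictions}

Let $Z=\Gamma_2\backslash G$.
The Haar measure descends to a probability measure $\mu$ of full support on this compact space, invariant under the right action of $G$.
Let $\gamma\in\Gamma$ act by $z\mapsto z\gamma^{-1}$.
The point $\Gamma_2g$ has finite $\Gamma$-orbit exactly when $g\Gamma g^{-1}$ is commensurable with $\Gamma_2$.

For nonempty $Y\subseteq X$ put $Z_Y=Z/G_{(Y)}$.
This is the set of restrictions $g|_Y$ of elements of $G$, up to post-composition with $\Gamma_2$.
It is finite if $Y$ is finite, and in general it is the inverse limit of the $Z_F$ over the finite $F\subseteq Y$.
We have $Z_X=Z$, and each $\gamma\in\Gamma$ induces a bijection $Z_Y\to Z_{\gamma Y}$.
We say that two points, or two measures, \emph{agree on $F$} if they have the same image in $Z_F$.

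We regard functions on $Z_Y$ as $G_{(Y)}$-invariant functions on $Z$.
Let $E_Y$ denote averaging over the compact group $G_{(Y)}$.
This is a self-adjoint projection of $L^2(Z,\mu)$.

\begin{lem}\label{lem:screen}
Let $S,T\subseteq X$ be nonempty and separated.
There is a finite nonempty $F\subseteq T$ with $G_{(F)}\subseteq G_{(T)}G_{(S)}$.
For any such $F$, we have $E_T\psi=E_F\psi$ for all continuous $G_{(S)}$-invariant functions $\psi$ on $Z$.
\end{lem}

\begin{proof}
The double coset $G_{(T)}G_{(S)}$ has nonempty interior, so it is open.
It contains $G_{(T)}$, which is the intersection of the compact groups $G_{(F)}$, so it contains one of them.
Then $G_{(T)}\leqslant G_{(F)}$ have the same orbit of the base point in $G/G_{(S)}$.
Their Haar measures both push forward to the unique $G_{(T)}$-invariant probability measure on this orbit.
Integrate the function $u\mapsto\psi(zu)$ against it.
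\end{proof}

We say that such an $F$ \emph{screens $T$ from $S$}.
This remains true if $F$ is enlarged within $T$, or if $S$ is made smaller.

\begin{lem}\label{lem:unique}
Suppose that $Y=\bigcup Y_i$, and that any two of the $Y_i$ are joined by a chain of such sets in which consecutive terms share a ball of radius $r$.
Then two points of $Z_Y$ that agree on every $Y_i$ are equal.
\end{lem}

\begin{proof}
Suppose that $\gamma_ig=g'$ on $Y_i$, where $\gamma_i\in\Gamma_2$.
If $Y_i\cap Y_j$ contains a ball of radius $r$, then $\gamma_i=\gamma_j$ by the choice of $r$.
So all the $\gamma_i$ coincide.
\end{proof}

\subsection{Tree decompositions}

Call a map from a subset of $X$ to $X$ \emph{genuine} if it is the restriction of an element of $G$.
By compactness, a map is genuine as soon as its restrictions to finite sets are.

Let $\Lambda\leqslant\Gamma$.
A set $Y\subseteq X$ is \emph{$\Lambda$-finite} if it is a finite union of $\Lambda$-orbits.
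Suppose that $\Lambda$ also acts on a tree, without inversions and with finite quotient.
A \emph{decomposition} of $Y$ over this tree is an equivariant family of subsets $Y_v\subseteq Y$, indexed by the vertices, with the following properties.
\begin{itemize}
\item[(D1)] For each $y\in Y$, the vertices $v$ with $y\in Y_v$ are the vertices of a finite nonempty subtree.
\item[(D2)] For each edge $e=uv$, the set $Y_e=Y_u\cap Y_v$ contains a ball of radius $r$.
\item[(D3)] A map $Y\to X$ that is genuine on every $Y_v$ is genuine.
\end{itemize}
By (D1), $Y_v$ is $\Lambda_v$-finite and $Y_e$ is $\Lambda_e$-finite.

\begin{lem}\label{lem:decomp}
In each of the following cases $Y$ has a decomposition, and it can be chosen so that a given finite subset of $Y$ lies in some $Y_v$.
\begin{enumerate}
\item $\Lambda=\Gamma$, the tree is $\cT$, and $Y=X$.
\item $\Lambda$ is free and quasiconvex, the tree is a Cayley tree $R$ of $\Lambda$, and $Y$ is a $\Lambda$-finite set containing a ball of radius $r$.
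\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $X$ is hyperbolic, $\pi_1X$ is normally generated by the loops of length at most $\rho$, for some $\rho\geq1$.
Choose a finite subtree $\cT_y\subseteq\cT$ for one $y$ in each $\Gamma$-orbit, extend equivariantly, and put $X_v=\{y: v\in\cT_y\}$.
By enlarging the $\cT_y$ we can force any given finite set into any given $X_v$ or $X_e$.
So we may assume that (D2) holds, that the given finite set lies in some $X_v$, and that so does every ball of radius $\rho$.
A map $X\to X$ that is genuine on all these balls is a colour preserving covering map, along which loops of length at most $\rho$ lift to loops.
It is therefore an element of $G$.

(2) Choose an equivariant map $\pi$ from $Y$ to the vertices of $R$, and let $Y_v$ be the preimage of the ball of radius $n$ about $v$.
An edge $e$ of $R$ divides $Y$ into two parts $Y^-$ and $Y^+$, which are separated because $\Lambda$ is quasiconvex.
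The open set $G_{(Y^-)}G_{(Y^+)}$ contains $G_{(Y)}$, so it contains $G_{(Y_e)}$ for large $n$.
There are finitely many orbits of edges, so we may fix $n$ such that this and (D2) hold for all $e$, and such that the given finite set lies in some $Y_v$.

Let $\phi$ be genuine on every $Y_v$.
Suppose inductively that $\phi$ agrees with $g\in G$ on the union $Y'$ of the $Y_v$ over a finite subtree.
Let $e$ join this subtree to a new vertex $w$, with the subtree on the side of $Y^-$, and let $\phi$ agree with $g'\in G$ on $Y_w$.
Then $g^{-1}g'$ fixes $Y_e$, so $g^{-1}g'=u^-u^+$ with $u^\pm\in G_{(Y^\pm)}$.
The element $gu^-$ agrees with $g$ on $Y^-$ and with $g'$ on $Y^+$.
Both $Y'\cap Y^+$ and $Y_w\cap Y^-$ lie in $Y_e$, where $g=g'$.
Hence $gu^-$ agrees with $\phi$ on $Y'\cup Y_w$.
This proves (D3).
\end{proof}

\subsection{Gluing equations}

Call a probability measure \emph{$\Lambda$-periodic} if it is $\Lambda$-invariant and finitely supported.
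The next argument follows the gluing in~\cite{Woodhouse}.
Invariant measures are used in a similar way in~\cite{Bowen,Agol}.

\begin{prop}\label{prop:glue}
Let $(Y_v)$ be a decomposition as in Lemma~\ref{lem:decomp}.
Let $(\nu_v)$ be an equivariant family of finitely supported probability measures on the spaces $Z_{Y_v}$, such that $\nu_u$ and $\nu_v$ agree on $Y_e$ for every edge $e=uv$.
Then some $\Lambda$-periodic measure on $Z_Y$ has image $\nu_v$ in $Z_{Y_v}$ for every $v$.
\end{prop}

\begin{proof}
Call a family of points $z_v\in Z_{Y_v}$ \emph{compatible} if $z_u$ and $z_v$ agree on $Y_e$ for every edge $e=uv$.
Working outwards from a root, we can represent such a family by elements $g_v\in G$ with $g_u=g_v$ on each $Y_e$.
By (D1) these define a map $Y\to X$, and by (D3) it is genuine.
With Lemma~\ref{lem:unique}, this identifies $Z_Y$ with the set of compatible families.

Let $\Omega_v$ be the support of $\nu_v$, and $\Omega_e$ its image in $Z_{Y_e}$ for an edge $e$ at $v$.
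There is a finite index normal subgroup $\Lambda'\lhd\Lambda$ such that $\Lambda'\cap\Lambda_v$ acts trivially on $\Omega_v$ for every $v$.
In case (1) this follows from separability, and in case (2) the stabilizers are trivial.
The sets $\Omega_v$ and $\Omega_e$, and the maps between them, now descend to the finite quotient $\Theta$ of the tree by $\Lambda'$.
Consider $\Lambda'$-invariant nonnegative weights $\omega$ on $\bigsqcup\Omega_v$ that satisfy
\[
\sum_{a\in\Omega_u,\ a\mapsto b}\omega(a)\;=\sum_{a\in\Omega_v,\ a\mapsto b}\omega(a)
\qquad\text{for all } e=uv \text{ and } b\in\Omega_e .
\]
This is a finite system with integer coefficients, and the $\nu_v$ give a solution.
That solution is therefore a nonnegative combination of nonnegative integer solutions.

Given a nonzero integer solution $\omega$, take $\omega(a)$ copies of the star of each vertex $v$ of $\Theta$ for each $a\in\Omega_v$, and label these copies by $a$.
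The equations let us match the half-edges over each edge $e$ so that matched labels have the same image in $\Omega_e$.
The result is a finite cover $\widehat\Theta\to\Theta$, possibly disconnected.
The quotient map from the tree to $\Theta$ has finitely many lifts to $\widehat\Theta$, one for each vertex of $\widehat\Theta$ over any given vertex.
They are permuted by $\Lambda'$, and each of them reads off a compatible family.
Counting these lifts gives a finitely supported $\Lambda'$-invariant measure on $Z_Y$ whose image in each $Z_{Y_v}$ is $\omega$.
Take the corresponding combination of these measures, and average it over $\Lambda/\Lambda'$.
\end{proof}

In the next two statements $\Lambda$ and $Y$ are as in Lemma~\ref{lem:decomp}(2).
The first is a form of Bowen's periodic approximation theorem for free groups~\cite{Bowen}.

\begin{cor}\label{cor:free}
Given a $\Lambda$-invariant probability measure $\lambda$ on $Z_Y$ and a finite nonempty $F\subseteq Y$, some $\Lambda$-periodic measure on $Z_Y$ agrees with $\lambda$ on $F$.
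\end{cor}

\begin{proof}
Choose a decomposition with $F$ contained in some $Y_v$.
The sets $Z_{Y_v}$ are finite, so Proposition~\ref{prop:glue} applies to the images of $\lambda$.
\end{proof}

\begin{lem}\label{lem:detect}
For each $\Lambda$-periodic measure $\nu$ on $Z_Y$ there is a finite $D\subseteq Y$ such that $\nu$ is the only $\Lambda$-invariant probability measure that agrees with $\nu$ on $D$.
\end{lem}

\begin{proof}
Let $\Omega$ be the support of $\nu$.
Choose a finite $F\subseteq Y$ that contains a ball of radius $r$, such that $\Lambda F=Y$ and $\Omega$ injects into $Z_F$.
Let $D$ be the union of $F$ and its translates $sF$ by the generators of $\Lambda$.
Suppose that an invariant measure $\lambda$ agrees with $\nu$ on $D$.
Then $\lambda$-almost every $z$ agrees, on each translate $aD$, with some $\omega_a\in\Omega$.
Since $aD\cap asD\supseteq asF$, we have $\omega_a=\omega_{as}$.
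So $\omega_a$ is independent of $a$, and $z\in\Omega$ by Lemma~\ref{lem:unique}.
Thus $\lambda$ is supported on $\Omega$, and it equals $\nu$ because the two agree on $F$.
\end{proof}

\section{Proof of the criterion}\label{sec:criterion}

Fix a finite nonempty $W\subseteq X$.
We will construct a $\Gamma$-periodic measure on $Z$ that agrees with $\mu$ on $W$.
Choose a decomposition $(X_v)$ of $X$ over $\cT$, with $W\subseteq X_{v_0}$.
All choices below are made for orbit representatives in $\cT$, including $v_0$, and are then extended equivariantly.

\subsection{Shadows}

Let $v$ be a vertex of $\cT$ and let $R$ be a Cayley tree of $\Gamma_v$.
Choose an equivariant map $\pi$ from $X_v$ to the vertices of $R$.
It is a quasi-isometry, because $\Gamma_v$ is quasiconvex.
For each edge $e$ at $v$, let $R_e$ be the convex hull of $\pi(X_e)$, and let $\pr_e:R\to R_e$ be the nearest point projection.

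The group $\Gamma_e$ acts cocompactly on $R_e$, so each vertex of $R$ lies in only finitely many $R_e$.
Hence there are finitely many $\Gamma_v$-orbits of triples $(e,e',p)$ with $p$ a vertex of $R_e\cap R_{e'}$.
If $e\neq e'$, then distinct vertices $p$ give distinct orbits, since $\Gamma_e\cap\Gamma_{e'}=1$.
So there is a constant $\kappa$ that bounds the diameter of $R_e\cap R_{e'}$ for all $e\neq e'$.
As $\pr_e(R_{e'})$ is either this intersection or a point,
\begin{equation}\label{eq:proj}
\operatorname{diam}\,\pr_e(R_{e'})\leq\kappa\qquad\text{for } e\neq e'.
\end{equation}
If $v=v_0$, we also require that $\kappa\geq\operatorname{diam}\pi(W)$.

For a vertex $p\in R_e$, define the \emph{shadow}
\[
S(e,p)=\{\,y\in X_v : d(\pr_e\pi(y),p)\leq\kappa\,\}.
\]
Every geodesic from $\pi(S(e,p))$ to $R_e$ passes within $\kappa$ of $p$, so $S(e,p)$ is separated from $X_e$.
By~\eqref{eq:proj}, each $X_{e'}$ with $e'\neq e$ lies in such a shadow, so it too is separated from $X_e$.
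Choose, $\Gamma_e$-equivariantly, finite sets $F(e,p)\subseteq X_e$ that screen $X_e$ from $S(e,p)$.

An edge $e$ of $\cT$ receives such sets from both of its endpoints, and they fall into finitely many $\Gamma_e$-orbits.
By Corollary~\ref{cor:free}, there is a $\Gamma_e$-periodic measure $\nu_e$ on $Z_{X_e}$ that agrees with $\mu$ on each of them.

\subsection{The Riesz product}

\begin{prop}\label{prop:riesz}
For each vertex $v$ there is a $\Gamma_v$-invariant probability measure $\lambda_v$ on $Z_{X_v}$ whose image in $Z_{X_e}$ is $\nu_e$ for every edge $e$ at $v$.
Moreover, $\lambda_{v_0}$ agrees with $\mu$ on $W$.
\end{prop}

\begin{proof}
For a finite nonempty $F\subseteq X_e$, let $d_{e,F}$ be the density of $\nu_e$ with respect to $\mu$ on the finite set $Z_F$.
Then $E_Fd_{e,F'}=d_{e,F}$ for $F\subseteq F'$, and $d_{e,F(e,p)}=1$.
Suppose that $F$ screens $X_e$ from $S$, that $F\subseteq F'\subseteq X_e$ with $F'$ finite, and that $\psi$ is continuous and $G_{(S)}$-invariant.
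Lemma~\ref{lem:screen} gives
\begin{equation}\label{eq:shrink}
\int d_{e,F'}\,\psi\,d\mu=\int d_{e,F'}\,E_{X_e}\psi\,d\mu=\int d_{e,F'}\,E_F\psi\,d\mu=\int d_{e,F}\,\psi\,d\mu .
\end{equation}

Let $\varphi$ be a function on $Z_B$, where $B\subseteq X_v$ is finite, and let $\cE$ be a finite set of edges at $v$.
Put
\[
I_\cE(\varphi)=\int\varphi\,\prod_{e\in\cE}d_{e,F_e}\;d\mu ,
\]
where the $F_e\subseteq X_e$ are sufficiently large finite sets.
This is well defined.
Indeed, for each $e\in\cE$ some finite set screens $X_e$ from the union of $B$ and the other $X_{e'}$ with $e'\in\cE$.
By~\eqref{eq:shrink}, the integral does not depend on $F_e$ once $F_e$ contains that set.

We now show that the most distant factor can be removed.
Fix a vertex $o\in R$, choose $e\in\cE$ with $d(o,R_e)$ maximal, and put $p=\pr_e(o)$.
For $x\in R$ we have
\begin{equation}\label{eq:tree}
\pr_e(x)=p\qquad\text{or}\qquad d(o,x)\geq d(o,R_e)+d(p,\pr_e(x)).
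\end{equation}
If $e'\in\cE-\{e\}$, then by~\eqref{eq:tree} the point of $R_{e'}$ nearest to $o$ projects to $p$.
So $X_{e'}\subseteq S(e,p)$, by~\eqref{eq:proj}.
Applying~\eqref{eq:shrink} with $F=F(e,p)$, we conclude that
\begin{equation}\label{eq:remove}
I_\cE(\varphi)=I_{\cE-\{e\}}(\varphi)\qquad\text{whenever } B\subseteq S(e,p).
\end{equation}
By~\eqref{eq:tree}, this condition holds if $\pi(B)$ lies within distance $d(o,R_e)+\kappa$ of $o$.

Suppose that $\pi(B)$ lies within distance $n$ of $o$.
Then~\eqref{eq:remove} lets us delete from $\cE$, in order of decreasing distance, all edges with $d(o,R_e)\geq n-\kappa$.
Only finitely many edges at $v$ fail this inequality.
Hence $I_\cE(\varphi)$ takes the same value for all sufficiently large $\cE$, and we call this value $\lambda_v(\varphi)$.
If $\pi(B)$ has diameter at most $\kappa$, we may take $o\in\pi(B)$ and delete every edge, which gives $\lambda_v(\varphi)=\int\varphi\,d\mu$.
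In particular $\lambda_v(1)=1$.
So $\lambda_v$ is a positive normalized linear functional on the locally constant functions on $Z_{X_v}$, that is, a probability measure.
It agrees with $\mu$ on $W$ if $v=v_0$.
Its definition does not involve $o$, so it is $\Gamma_v$-invariant.

Finally, suppose that $B\subseteq X_{e_0}$, and take $o\in R_{e_0}$ and $\cE\ni e_0$.
Delete the edges $e\neq e_0$ in order of decreasing distance from $o$.
At each step $B\subseteq X_{e_0}\subseteq S(e,p)$, so~\eqref{eq:remove} applies.
What remains is $I_{\{e_0\}}(\varphi)=\int\varphi\,d\nu_{e_0}$.
\end{proof}

\subsection{Constructing a finite orbit}

For each edge $e$, let $D_e\subseteq X_e$ be the finite set that Lemma~\ref{lem:detect} provides for $\nu_e$.
By Corollary~\ref{cor:free}, there is a $\Gamma_v$-periodic measure $\nu_v$ on $Z_{X_v}$ that agrees with $\lambda_v$ on $D_e$, for one edge $e$ from each $\Gamma_v$-orbit of edges at $v$.
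If $v=v_0$, we also require agreement on $W$.
The image of $\nu_v$ in $Z_{X_e}$ is $\Gamma_e$-invariant, so it equals $\nu_e$ for these edges, and by equivariance for all edges at $v$.
Proposition~\ref{prop:glue} now gives a $\Gamma$-periodic measure $\nu$ on $Z$ that agrees with $\mu$ on $W$.

Let $g_0\in G$.
Since $\mu$ has full support, some atom of $\nu$ agrees with $\Gamma_2g_0$ on $W$.
We can write this atom as $\Gamma_2g$ with $g|_W=g_0|_W$.
Its $\Gamma$-orbit is finite, so $g\Gamma_1g^{-1}$ is commensurable with $\Gamma_2$.
As $g_0$ and $W$ were arbitrary, this proves Theorem~\ref{thm:criterion}. \qed

\section{Proof of the main theorems}\label{sec:polygons}

Let $P$, $G$ and $\Gamma_1$ be as in Theorem~\ref{thm:lattices}.
Subdivide $P$ into a square complex $P^\square$ by bisecting every edge and joining the centre of each polygon to the midpoints of its sides.
All links have girth at least four, so $P^\square$ is CAT(0).
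If we instead give each square the shape of one fifth of a regular right-angled hyperbolic pentagon, we obtain a CAT($-1$) metric, since $|f|\geq5$.
Hence $\Gamma_1$ is hyperbolic, and by Agol's theorem~\cite{Agol} it is virtually compact special.
Fix a torsion-free subgroup $\Gamma\leqslant\Gamma_1$ of finite index.
It acts freely on the cells of $P$.

\subsection{Convex subcomplexes}

Convexity always refers to the cubical structure of $P^\square$.
We use the following standard facts.
A connected subcomplex is convex exactly when its links are full subgraphs.
Intersections of convex subcomplexes are convex, and three convex subcomplexes that meet pairwise have a common point.
Hyperplanes are trees.
Since $P^\square$ is hyperbolic, the convex hull of a quasiconvex set lies in a neighbourhood of that set whose radius depends only on the quasiconvexity constant~\cite{Haglund08,SageevWise}.

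The closed cells of $P$ map to $P^\square$ by local isometries, so they are embedded and convex.
Let $Q$ be a convex subcomplex of $P$ and $f\not\subseteq Q$ a polygon.
Then $f\cap Q$ is connected and cannot contain two consecutive sides of $f$, so it is empty, a vertex, or an edge.
In particular, distinct cells of $P$ meet in at most an edge.

For a nonempty convex subcomplex $Q$ of $P^\square$, let $N(Q)$ be the union of the closed cells of $P$ that meet $Q$.
If two such cells meet each other, then their intersection meets $Q$.
Therefore:
\begin{itemize}
\item[$(*)$] If distinct closed cells of $P$ meet $Q$ and share a vertex $w\notin Q$, then their intersection is an edge that contains $w$ and meets $Q$.
\end{itemize}

\begin{lem}\label{lem:shell}
The subcomplex $N(Q)$ is convex.
If $Q$ is a subcomplex of $P$, then $N(Q)$ is obtained from $Q$ by a well-ordered sequence of moves of the following two kinds.
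\begin{itemize}
\item[(M1)] Attach an edge along one endpoint, the other endpoint being new.
\item[(M2)] Attach a polygon along two consecutive sides, all its other sides and vertices being new.
\end{itemize}
\end{lem}

\begin{proof}
A subcomplex of $P$ has full links at midpoints and centres, so we need only consider a vertex $w$ of $P$ in $N(Q)$.
If $w\in Q$, its link in $N(Q)$ is the whole link.
Otherwise, by $(*)$, either a single cell through $w$ meets $Q$, or all such cells contain a common edge through $w$ that meets $Q$.
So the link of $w$ in $N(Q)$ is a single edge or the star of a vertex.
These are full subgraphs, since links are simplicial and have no triangles.

Now let $Q$ be a subcomplex of $P$.
Call a cell \emph{new} if it meets $Q$ and is not contained in $Q$, and call a new edge a \emph{spoke}.
A spoke has exactly one endpoint in $Q$, and a new polygon contains exactly two spokes.
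By $(*)$, the intersection of two distinct new cells either lies in $Q$ or is a spoke.

Form a graph whose vertices are the spokes, in which each new polygon that meets $Q$ in an edge joins its two spokes.
The two squares of this polygon along that edge carry a segment of a hyperplane of $P^\square$, running between the inner halves of the two spokes.
So a cycle in our graph would give an embedded loop in a hyperplane, and the graph is a forest.

Choose a root in each component, and attach the roots by (M1).
Next attach the polygons that form the edges of the forest, in order of distance from the roots.
Each meets the complex built so far in exactly one edge of $Q$ and one spoke, so this is a move (M2).
All spokes are now present.
Finally attach, along their two spokes, the new polygons that meet $Q$ in a vertex.
\end{proof}

Since $P=\bigcup_nN^n(Q)$, the whole of $P$ is obtained by these moves from any nonempty convex subcomplex of $P$.

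\subsection{Splitting the lattice}

The first half of the next lemma is the perimeter argument of McCammond and Wise~\cite{MW}, which we include for completeness.

\begin{lem}\label{lem:lqc}
The group $\Gamma$ is locally quasiconvex and virtually free-by-cyclic.
\end{lem}

\begin{proof}
Let $H\leqslant\Gamma$ be finitely generated.
Among the nonempty, connected, $H$-cocompact subcomplexes $Y\subseteq P$, choose one that minimizes
\[
\sum_{e\in H\backslash Y}q(e)-\sum_{f\in H\backslash Y}|f| .
\]
This is a nonnegative integer: it counts the orbits of pairs $e\subseteq f$ with $e\subseteq Y$ and $f\not\subseteq Y$.
If $|f|-2$ consecutive sides of a polygon $f$ lie in $Y$, then $f\subseteq Y$.
Otherwise, adding the orbit of $f$ would change the sum by at most $q(e)+q(e')-|f|<0$, where $e,e'$ are the remaining sides.

Let $Q$ be a finite convex subcomplex of $P$.
Two vertices of $Y\cap Q$ are joined by an embedded edge path in $Y\cap N^n(Q)$, for some $n$.
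Undo the moves of Lemma~\ref{lem:shell} one at a time.
The path cannot use the edge of a move (M1) that is being undone.
If it uses a new side of a move (M2), then it uses all $|f|-2$ new sides.
In that case $f\subseteq Y$, so we can reroute the path along the two old sides and then shorten it to an embedded path.
Hence the two vertices are joined in $Y\cap Q$.
Apply this with $Q=N(Q')$, where $Q'$ is the convex hull of a geodesic between two vertices of $Y$.
The endpoints are then joined by a path in $Y$ that stays uniformly close to the geodesic, so the geodesic stays uniformly close to $Y$.
Thus $H$ is quasiconvex.

Next let $c$ be a square-summable cellular $2$-cycle on $P$.
Let $Q_0$ be a vertex and put $Q_n=N^n(Q_0)$.
For $n\geq1$, let $m_n$ be the sum of $c(f)^2$ over the polygons $f$ that lie in $Q_n$ but not in $Q_{n-1}$.
Such an $f$ has at least $|f|-3$ sides $b$ that are disjoint from $Q_{n-1}$.
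By $(*)$, any other polygon $f'$ containing $b$ is not in $Q_n$.
So $f'\subseteq Q_{n+1}$ and $f'\cap Q_n=b$, and in particular $f'$ determines the pair $(f,b)$.
There are $q(b)-1\leq|f|-3$ such polygons $f'$, so the cycle condition at $b$ and the Cauchy--Schwarz inequality give
\[
c(f)^2\leq(|f|-3)\sum_{f'\supseteq b,\ f'\neq f}c(f')^2 .
\]
Summing over $b$ and $f$ gives $m_n\leq m_{n+1}$.
As $\sum m_n$ is finite, $c=0$.

Since $P$ is contractible, $\Gamma$ has cohomological dimension at most two and its second $L^2$-Betti number vanishes.
Kielak and Linton proved that a hyperbolic, virtually compact special group with these two properties is virtually free-by-cyclic, where the free kernel may have infinite rank~\cite[Theorem 1.1]{KL}.
\end{proof}

\begin{lem}\label{lem:fbc}
A locally quasiconvex, virtually free-by-cyclic hyperbolic group has a finite index subgroup that is a malnormal graph of free groups.
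\end{lem}

\begin{proof}
A free group acts on a point, so we may assume that the group is $\FF\rtimes\langle t\rangle$, with $\FF$ free and $t$ of infinite order.
For $H\leqslant\FF$ write $H_i=t^iHt^{-i}$.
We first obtain an HNN splitting over free factors; compare~\cite[Theorem 4.1]{Linton}.

By Feighn and Handel~\cite[Proposition 2.3]{FH}, the group is an HNN extension of a finitely generated subgroup $C*E\leqslant\FF$, in which the stable letter $t$ conjugates $C$ to $C_1\leqslant C*E$.
So $\FF$ is the iterated amalgam of the groups $C_i*E_i$ along the $C_i$.
This gives
\[
\FF=\FF^-*E_0*E_1*\cdots,
\]
where $\FF^-$ is generated by the $C_i*E_i$ with $i<0$, and contains $C$.
Let $D$ be the smallest free factor of $\FF$ containing $C$.
It is finitely generated and is a free factor of $\FF^-$.
For $n\geq1$, the group $L=D*E_0*\cdots*E_{n-1}$ is therefore a free factor of $\FF$.
It contains $C_n$, and hence $D_n$.
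So both $D$ and $D_n$ are free factors of $L$.

The HNN extension of $L$ along $D\to D_n$ maps onto $\FF\rtimes\langle t^n\rangle$.
The kernel of its map to $\mathbb{Z}$ is the ascending union of the groups $D_{-jn}*E_{-jn}*E_{-jn+1}*\cdots$, each of which injects into $\FF$.
So this HNN extension is isomorphic to $\FF\rtimes\langle t^n\rangle$.
Its vertex and edge groups are finitely generated, hence quasiconvex.

Free factors are malnormal, so it remains to choose $n$ such that $D\cap gD_ng^{-1}=1$ for all $g\in L$.
Consider the Bass--Serre tree of the splitting with $n=1$, whose edges are the cosets of $D$.
A quasiconvex subgroup has finite height~\cite{GMRS}, so there is an $n$ such that no nontrivial element fixes $n+1$ distinct edges of this tree.
An element of $D\cap gD_ng^{-1}$ fixes two edges whose cosets differ by $n$ under the map to $\mathbb{Z}$.
It therefore fixes a path of at least $n+1$ edges, and is trivial.
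\end{proof}

\subsection{The perimeter of a system of subgroups}

A \emph{system} assigns a compact open subgroup $K_\sigma\leqslant G$ to each edge and polygon $\sigma$ of $P$, so that:
\begin{itemize}
\item $gK_\sigma g^{-1}=K_{g\sigma}$ for all $g\in G$;
\item $K_\sigma$ fixes pointwise every closed cell that contains $\sigma$;
\item $K_e\leqslant K_f$ whenever $e$ is a side of $f$.
\end{itemize}
For example, $K_\sigma$ could be the full pointwise stabilizer of the cells containing $\sigma$.
Since $K_f$ fixes each side $e$ of $f$, equivariance implies that $K_e$ is normal in $K_f$.

\begin{prop}\label{prop:system}
There is a system in which $K_f=K_{b_1}K_{b_2}\cdots K_{b_m}$ whenever $b_1,\dots,b_m$ are $m=|f|-2$ consecutive sides of a polygon $f$.
\end{prop}

\begin{proof}
Define the \emph{perimeter} of a system to be the product of the indices $[K_f:K_e]$ over the $\Gamma$-orbits of pairs $e\subseteq f$.
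This is a positive integer, and we choose a system that minimizes it.
The group $G$ contains a lattice, so its Haar measure $\operatorname{vol}$ is invariant under conjugation.
The logarithm of the perimeter is therefore
\begin{equation}\label{eq:perimeter}
\sum_{f\in\Gamma\backslash P}|f|\log\operatorname{vol}(K_f)-\sum_{e\in\Gamma\backslash P}q(e)\log\operatorname{vol}(K_e).
\end{equation}

Fix a polygon $f$, and let $\beta_1,\dots,\beta_{|f|}$ be its arcs of $|f|-2$ consecutive sides.
By normality, the product $L_j$ of the groups $K_b$ with $b\in\beta_j$ is an open subgroup of $K_f$, independent of the order of the factors.
Put
\[
K'_f=\bigcap_jL_j,\qquad K'_e=K_e\cap\bigcap_{f\supseteq e}K'_f .
\]
This is again a system.

Let $M_0=K_f$ and $M_j=M_{j-1}\cap L_j$.
For a side $e$ of $f$, the index $[K_e\cap M_{j-1}:K_e\cap M_j]$ is at most $[M_{j-1}:M_j]$, and it equals $1$ if $e\in\beta_j$.
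The two sides outside $\beta_j$ are consecutive, so their values of $q$ sum to at most $|f|-1$.
Summing over $j$, we get
\[
\sum_{e\subseteq f}q(e)\log[K_e:K_e\cap K'_f]\leq(|f|-1)\log[K_f:K'_f].
\]
We also have $\log[K_e:K'_e]\leq\sum_{f\supseteq e}\log[K_e:K_e\cap K'_f]$.
Passing to the new system therefore changes~\eqref{eq:perimeter} by
\[
\sum_{e\in\Gamma\backslash P}q(e)\log[K_e:K'_e]-\sum_{f\in\Gamma\backslash P}|f|\log[K_f:K'_f]\;\leq\;-\sum_{f\in\Gamma\backslash P}\log[K_f:K'_f].
\]
By minimality $K'_f=K_f$ for all $f$, and so every $L_j$ equals $K_f$.
\end{proof}

\subsection{Independence}

Let $X$ be the graph whose vertices are the cells of $P$, with two cells adjacent when one is a face of the other.
Colour each cell by its dimension and its given colour.
As closed cells of $P$ are embedded, the group of colour preserving automorphisms of $X$ is $G$.
Also, $X$ is equivariantly quasi-isometric to $P$.

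\begin{prop}\label{prop:independent}
The group $G$ is independent.
\end{prop}

\begin{proof}
Fix a system as in Proposition~\ref{prop:system}.
A \emph{section} over a subcomplex $Q\subseteq P$ assigns an element $g_v\in G$ to each vertex $v$ of $Q$, so that $g_u^{-1}g_v\in K_e$ for each edge $e=uv$ of $Q$.

Every section over a convex subcomplex extends over $P$.
By Lemma~\ref{lem:shell}, it is enough to extend across each move.
For (M1), copy the value at the old endpoint.
For (M2), let $u$ and $w$ be the ends of the arc of two old sides of $f$.
Then $g_u^{-1}g_w\in K_f=K_{b_1}\cdots K_{b_m}$, where $b_1,\dots,b_m$ are the new sides in order from $u$ to $w$.
A factorization of $g_u^{-1}g_w$ in this product supplies the values at the new vertices.

Now let $(g_v)$ be a section over $P$.
If $u$ and $v$ are vertices of a closed cell, then $g_u$ and $g_v$ agree on that cell, because $K_e$ fixes every cell containing $e$.
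So there is a map $h:P\to P$ that agrees with $g_v$ on all cells containing $v$, for every $v$.
It is a colour preserving covering map, and $P$ is simply connected, so $h\in G$.

Let $S$ and $T$ be nonempty separated sets of cells, and fix a vertex $o$.
Let $H_S$ be the union of the geodesics from $o$ to the vertices of the cells in $S$, and define $H_T$ likewise.
These two sets are separated, and their union is quasiconvex.
Applying $N$ to its convex hull, we obtain a convex subcomplex $Q\subseteq P$ that contains $H_S\cup H_T$ and lies within some distance $c$ of it.
Let $V$ be the set of vertices of $Q$ within distance $c$ of $H_T$.
All other vertices of $Q$ lie within $c$ of $H_S$.
By separation, only finitely many edges of $Q$ have exactly one endpoint in $V$, and only finitely many cells of $S$ have a vertex in $V$.

Let $g$ lie in $K_e$ for each of these edges, and fix each of these cells pointwise.
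Such elements form a neighbourhood of the identity.
Setting $g_v=g$ for $v\in V$, and $g_v=1$ for the other vertices of $Q$, defines a section over $Q$.
Extend it over $P$.
The resulting $h\in G$ agrees with $g$ on $T$ and is trivial on $S$.
\end{proof}

\begin{rem}
Independence does not follow from hyperbolicity alone.
Take a hyperbolic group with an infinite, finitely generated normal subgroup $H$ of infinite index.
To its labelled Cayley graph attach two copies of a Cayley graph of $H$ along each coset, subdividing so as to record all labels by colours.
Exchanging the two copies over a distant coset is an automorphism close to the identity.
But every coset accumulates on the whole boundary, so an automorphism that is trivial near one boundary point is trivial.
\end{rem}

\subsection{The common cover}

By Lemmas~\ref{lem:lqc} and~\ref{lem:fbc}, a finite index subgroup of $\Gamma_1$ is a malnormal graph of free groups.
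By Proposition~\ref{prop:independent}, $G$ is independent.
So Theorem~\ref{thm:criterion} applies to the graph $X$, and Theorem~\ref{thm:lattices} follows.

For Theorem~\ref{thm:covers}, identify both universal covers with a single complex $P$, which is long because the conditions are local.
The deck groups $\Gamma_1$ and $\Gamma_2$ are uniform lattices in $\Aut(P)$.
Choose $g$ such that $\Lambda=g\Gamma_1g^{-1}\cap\Gamma_2$ has finite index in both $g\Gamma_1g^{-1}$ and $\Gamma_2$.
Then $\Lambda\backslash P$ is a finite cover of $X_2$ and, by way of $g^{-1}$, of $X_1$. \qed

\end{document}
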